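\documentclass[12pt]{amsart}
\usepackage[letterpaper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\NN}{\widehat N}
\newcommand{\ff}{\mathsf f}
\newcommand{\yy}{\mathsf y}

\begin{document}
\title[Anosov flows, thermostats and Finsler metrics]{Anosov flows on unit tangent bundles: thermostats and Finsler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Anosov flow on the unit tangent bundle of a closed oriented surface is smoothly orbit equivalent to a thermostat, and that every contact one is smoothly conjugate to the geodesic flow of a Finsler metric. The points of the surface are found as closed curves in the orbit space, by means of a parabolic equation. It follows that the topological entropy of Anosov contact forms of unit volume on these manifolds cannot collapse.
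\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented surface of genus at least two and let $\pi:T_1M\to M$ be its bundle of tangent half-lines. Ghys proved in 1984 that every Anosov flow on $T_1M$ is topologically orbit equivalent to the geodesic flow of a hyperbolic metric \cite{Ghy84}. The equivalence is almost never differentiable. Up to smooth orbit equivalence these flows form an infinite-dimensional space, recently described in the $C^{1+\text{H\"older}}$ category by Gu and Shi \cite{GS26}.

The geometric examples come from second order differential equations on $M$. Given a Riemannian metric $g$, with geodesic and vertical vector fields $X$ and $V$ on its unit circle bundle $SM$, a \emph{thermostat} is the flow of
\[X+\lambda V,\qquad \lambda\in C^\infty(SM).\]
The classical \emph{contact} examples are geodesic flows of Finsler metrics (smooth, quadratically convex, not necessarily reversible). Foulon and Hasselblatt \cite{FH13} found contact Anosov flows that are not Finsler, but these live on other manifolds. This leaves a realization problem: does $T_1M$ carry Anosov flows other than thermostats, or contact Anosov flows other than Finsler flows? The second half asks for the range of the marked length spectrum map on Anosov Finsler metrics. For general Reeb flows the difference is real. Frauenfelder, Labrousse and Schlenk \cite[\S7.2]{FLS15} asked for a positive lower bound on the entropy of Reeb flows of unit volume on the unit cotangent bundle of $M$. Abbondandolo, Alves, Sa\u{g}lam and Schlenk \cite{AASS23} showed that there is one for Finsler flows and none in general.

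As far as we know, apart from small perturbations of known examples, the problem has been solved only for finite-dimensional families. The closest result is due to Ceki\'c and Paternain \cite{CP25}. Answering a question from \cite{Pat07}, they showed that the quasi-Fuchsian flows of \cite{Ghy92} are the thermostats defined by the coupled vortex equations of degree two (see \cite{MP19} for higher degrees). They identify each tangent circle of $\widetilde M$ with both the circle of weak stable leaves and the circle of weak unstable leaves, and they let a geometric PDE choose these identifications. A point of $\widetilde M$ thereby becomes a diffeomorphism between the two circles, whose graph is a closed curve in the space of orbits.

We extend the thermostat description of \cite{CP25} to general flows, and our points are also closed curves in the space of orbits. The harmonic maps used there rely on the two circles being projective, which fails for a general flow. We use a parabolic equation for the closed curves themselves.

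Let $F$ be an Anosov vector field on $T_1M$. By Ghys' theorem, each nontrivial free homotopy class $\mathfrak c$ of $M$ contains the projection of exactly one (possibly iterated) closed orbit; let $\ell_F(\mathfrak c)$ be its period. A map from $T_1M$ to a bundle over $M$ \emph{preserves the marking} if its projection to $M$ is homotopic to $\pi$. Smooth always means $C^\infty$.

\begin{Theorem}\label{thm:main}
Let $F$ be a smooth Anosov vector field on $T_1M$.
\begin{enumerate}[topsep=4pt,itemsep=4pt,label=\alph*.]
\item For any Riemannian metric on $M$ there are a smooth diffeomorphism $\Phi:T_1M\to SM$ preserving the marking and smooth functions $\lambda$ and $\varrho>0$ such that $\Phi_*F=\varrho\,(X+\lambda V)$.
\item If $F$ is the Reeb field of a contact form $\alpha$, then there are a Finsler metric on $M$ and a smooth diffeomorphism from $T_1M$ to its unit cotangent bundle which preserves the marking and pulls the Liouville form back to $\alpha$. In particular, the flow of $F$ is smoothly conjugate to the Finsler geodesic flow.
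\item The metric in Item b can be chosen reversible if and only if $\ell_F(\mathfrak c)=\ell_F(\mathfrak c^{-1})$ for all $\mathfrak c$.
\item In the situation of Item b,
\[h_{\mathrm{top}}(F)^2\int_{T_1M}|\alpha\wedge d\alpha|\ \geq\ 2\pi|\chi(M)|,\]
and $2\pi$ may be replaced by $8\pi$ under the condition of Item c.
\end{enumerate}
\end{Theorem}

Item a is a smooth counterpart of Ghys' theorem. Item b says that the marked length spectra of Anosov Finsler metrics are exactly the period functions of contact Anosov flows on $T_1M$, so fibrewise convexity imposes no further constraint. Item d answers the question of \cite{FLS15} positively for Anosov flows. In \S\ref{ssec:dominated} we also use a fibrewise identification to produce, in every genus at least two, a projectively Anosov thermostat that is not Anosov. This answers a question of Echevarr\'ia Cuesta and Marshall Reber \cite{EM25}, who found such examples on the torus.

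The construction has four steps.
\begin{itemize}
\item The orbit space of $F$ is an annulus, and we regard its two foliations as light rays. A suitable coframe defines a curvature flow $\Psi_t$ of closed spacelike curves, which exists for all time and smooths rough data.
\item Ghys' theorem supplies a family of rough curves, any two of which cross at most twice. The flow preserves this property. We select a two-parameter subfamily whose lengths stay bounded.
\item Along a sequence $t\to\infty$ this subfamily converges to a surface $\mc S$ in the space of curves. The initial family is only continuous in its parameters, but Sturm's theory forces $\mc S$ to be $C^1$.
\item A smooth approximation of $\mc S$ gives a new fibration of $T_1M$, for which $F$ is a second order equation. In the contact case all the curves have zero action, and this yields the Finsler metric.
\end{itemize}

Several ingredients have precedents. Recovering an Anosov flow from tangent directions to its orbit space is an idea found in \cite{Bar01}, and recognising a Finsler surface from a coframe is the viewpoint of \cite{Bry95}. Our coframe refines the bi-contact structures of \cite{Mit95,ET98}; compare \cite{Hoz24}. Hsu \cite{Hsu19} and Sabourau \cite{Sab19} apply curve shortening to all geodesics of a given surface at once, whereas here the surface is the unknown. The favourable sign in our curvature estimate is the usual one in Lorentzian geometry \cite{EH91}. Unordered boundaries of basins are a standard tool for monotone systems \cite{Hir88}, and Lemma \ref{lem:linear} is a variant of the Floquet theory of \cite{CLM95}. Passing from a convex hypersurface to a Finsler metric by an exact translation is as in \cite{CIPP98}.

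We do not treat fibrewise covers of $T_1M$, where the curves cross more than twice and crossings may disappear under $\Psi_t$. Nor do we know whether the metric in Item b can be given negative flag curvature.

Section \ref{sec:prelim} sets up the orbit space, the coframe and the facts we need about zeros of parabolic equations. The semiflow is constructed in Section \ref{sec:flow} and the surface $\mc S$ in Section \ref{sec:S}. Items a and b are proved in Section \ref{sec:proof}, and Items c and d in Section \ref{sec:mls}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Geometry of the orbit space}\label{ssec:orbit}
Write $M=\Gamma\backslash\HH$ and $N=T_1M$, and let $\varphi_t$ be the flow of $F$. By \cite[Th\'eor\`eme A]{Ghy84} there is a homeomorphism $h$ of $N$ taking the oriented orbits of $F$ to those of the hyperbolic geodesic flow. (Ghys allows a finite cover, which is trivial here by a comparison of Euler numbers; see the proof of \cite[Theorem 3.6]{CS26}.) It matches the weak foliations. Let $\NN\to N$ be the $\Gamma$-cover that $h$ identifies with $T_1\HH$. The lifted flow is free and proper, so there is a smooth principal $\R$-bundle $p:\NN\to\OO$ over the orbit space, on which $\Gamma$ acts smoothly.

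Through $h$, the points of $\OO$ are the oriented geodesics of $\HH$. With $\partial\HH=\R/\Z$ we write them as pairs of endpoints $(\xi,\eta)$, $\xi<\eta<\xi+1$, modulo $\Z(1,1)$. This identification is only a homeomorphism. However, the weak foliations of a smooth three-dimensional Anosov flow are $C^1$ \cite{Has94}, so both leaf spaces are $C^1$ circles. Hence there are increasing homeomorphisms $a=a(\xi)$ and $b=b(\eta)$ of $\R$, commuting with integer translations, such that
\[\theta=\tfrac12(a+b)\in\R/\Z,\qquad y=\tfrac12(b-a)\]
are $C^1$ coordinates on $\OO$. In them $\OO=\{y_-(\theta)<y<y_+(\theta)\}$, where $y_\pm$ are $1$-Lipschitz.

A tangent half-line is \emph{spacelike} if $da$ and $db$ are positive on it, that is, if it is spanned by $\partial_\theta+\nu\partial_y$ with $|\nu|<1$. Let $\XX$ be the convex set of $1$-Lipschitz functions $f$ on $\R/\Z$ with $y_-<f<y_+$, with the uniform norm $\|\cdot\|$. We identify $f$ with its graph. These graphs are the closed curves going once around $\OO$ along which $\xi$ and $\eta$ are nondecreasing, so $\Gamma$ acts on $\XX$, preserving the order. Let $\XX^\infty\subset\XX$ consist of the smooth spacelike curves.

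If $P_\varepsilon$ is the heat semigroup of the circle, $f\in\XX$ and $\varepsilon>0$ is small, then $P_\varepsilon f$ is a spacelike $C^1$ curve. It can be $C^1$-approximated by elements of $\XX^\infty$, which we call \emph{regularizations} of $f$. In particular $\XX^\infty$ is dense in $\XX$.

For $x\in\HH$ and $r\in\R$, let $f_{x,r}\in\XX$ be the set of oriented geodesics at signed distance $r$ from $x$. This family is continuous and $\gamma f_{x,r}=f_{\gamma x,r}$. With the right sign convention, $f_{x,r}$ increases strictly from $y_-$ to $y_+$ as $r$ runs over $\R$. In the hyperboloid model these curves are sections of the de Sitter quadric by spacelike affine planes, so two of them meet in at most two points.

We also fix \emph{smooth coordinates} $(\vartheta,\yy)$ on $\OO$ with the same range as $(\theta,y)$, and so close to them in the strong $C^1$ topology that $d\vartheta>0$ on spacelike half-lines. Each $f\in\XX^\infty$ is then a smooth graph $\yy=\ff(\vartheta)$.

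\subsection{An adapted coframe}
Choose continuous $1$-forms $\omega^u,\omega^s$ on $N$ whose lifts are positive multiples of $p^*db$ and $p^*da$, normalised with an adapted metric so that
\[\mc L_F\omega^u=r_u\omega^u,\qquad \mc L_F\omega^s=-r_s\omega^s,\qquad 0<c\le r_u,r_s\le C.\]
We run the argument in two cases: (G), for an arbitrary $F$, and (R), when $F$ is the Reeb field of a given contact form.

\begin{Lemma}\label{lem:frame}
There is a smooth coframe $\{\alpha,\beta,\psi\}$ on $N$, with dual frame $\{F,H,W\}$, such that $\omega^u(W),\omega^s(W),\omega^u(H)>0>\omega^s(H)$ and
\begin{equation}\label{eq:structure}
\begin{split}
d\psi&=m\,\alpha\wedge\beta+e_1\,\beta\wedge\psi,\\
d\beta&=\alpha\wedge(k\psi+q\beta)+e_2\,\beta\wedge\psi,\\
d\alpha&=\alpha\wedge(e_3\beta+e_4\psi)+e_5\,\beta\wedge\psi,
\end{split}
\end{equation}
where $m$, $k$ and $m+F(q/k)$ are positive. In case {\rm(G)} we have $e_1=0$. In case {\rm(R)}, $\alpha$ is the given contact form, $e_3=e_4=0$ and $e_5=\pm1$.
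\end{Lemma}

\begin{proof}
Let $\chi_T(t)=T^{-1}\chi(t/T)$, where $\chi\ge0$ is a bump function of integral one. Multiplying $\omega^u$ by $\exp\int\chi_T(t)\int_0^tr_u\circ\varphi_{t'}\,dt'dt$ replaces $r_u$ by $\int\chi_T(t)\,r_u\circ\varphi_t\,dt$. Do the analogous thing for $\omega^s$. The bounds $c,C$ are unchanged, and now $F^jr_u$ and $F^jr_s$ are $O(T^{-j})$.

For $\psi=\omega^u+\omega^s$ and $\beta=\mc L_F\psi=r_u\omega^u-r_s\omega^s$ we find $\mc L_F\beta=k\psi+q\beta$, with
\[k=r_ur_s+\frac{r_sFr_u-r_uFr_s}{r_u+r_s},\qquad q=r_u-r_s+\frac{Fr_u+Fr_s}{r_u+r_s}.\]
For large $T$ we get $k>0$ and $1+F(q/k)>0$, and the sign conditions hold for any $\alpha$ with $\alpha(F)=1$. These conditions are open under uniform perturbation of $\mc L_F^j\psi$, $j\le3$, among forms vanishing on $F$. A smooth such perturbation exists: convolve $\psi$ along the flow with a narrow bump function, and inside the convolution replace $\psi$ by a uniformly close smooth form vanishing on $F$. This gives \eqref{eq:structure} with $m=1$.

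In case (G), replace $\alpha$ by $\alpha-e_1\psi$. In case (R) we have $d\alpha=e_5\,\beta\wedge\psi$ with $e_5\neq0$, and we replace $\beta$ by $|e_5|\beta$. Then $m$ and $k$ stay positive, and $q=0$ because $\beta\wedge\psi=\pm d\alpha$ is invariant.
\end{proof}

Since $\beta_z$ and $\psi_z$ vanish on $F$, we may regard them as covectors at $p(z)$.

\begin{Lemma}\label{lem:lift}
The map $z\mapsto\R_{>0}\,dp(W_z)$ is a diffeomorphism from $\NN$ onto the manifold of spacelike half-lines, and the slope $\nu$ is strictly decreasing along orbits. There is $\delta\in(0,1)$ such that, for $p(z)$ in a compact set $K$,
\begin{equation}\label{eq:bounds}
\psi_z(\partial_\theta+\nu\partial_y)\le C_K,\qquad C_K^{-1}\le\beta_z(\partial_y)\le C_K(1-|\nu|)^{\delta-1}.
\end{equation}
\end{Lemma}

\begin{proof}
As $\beta([F,W])=-k\neq0$, the slope has nonzero derivative along orbits. Write $z=\varphi_t(z_0)$ with $z_0$ in a compact section over $K$, and put $R_{u,s}=\int_0^tr_{u,s}(\varphi_{t'}z_0)\,dt'$. Up to factors bounded above and below, $\omega^u_z\asymp e^{R_u}db$ and $\omega_z^s\asymp e^{-R_s}da$. The sign conditions give
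\[\psi_z(\partial_\theta+\nu\partial_y)\asymp e^{R_u}(1+\nu)\asymp e^{-R_s}(1-\nu),\qquad \beta_z(\partial_y)\asymp e^{R_u}+e^{-R_s}.\]
Thus $\nu\to\mp1$ as $t\to\pm\infty$, which proves the first assertion. Moreover $1-|\nu|\asymp e^{-|R_u+R_s|}$, and $|R_u|,|R_s|\le(1-\delta)|R_u+R_s|$ for $\delta=c/(c+C)$. This gives \eqref{eq:bounds}.
\end{proof}

Consequently $(\vartheta,\yy,d\yy/d\vartheta)$ are smooth coordinates on $\NN$, and the tangent half-lines of $f\in\XX^\infty$ form a closed curve $\hat f\subset\NN$, its \emph{lift}. On it $\beta=0$ and $ds:=\psi>0$. We define the \emph{curvature} $\kappa$ and the \emph{length} $L$ by
\[\partial_s\hat f=W+\kappa F,\qquad L(f)=\int_{\hat f}\psi.\]
By \eqref{eq:bounds}, an arc of $f$ contained in $K$ has length at most $C_K$.

\subsection{Zeros of solutions to parabolic equations}
Consider
\begin{equation}\label{eq:linear}
u_t=c_2u_{\theta\theta}+c_1u_\theta+c_0u,\qquad c_2>0,
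\end{equation}
with smooth coefficients, for $\theta\in\R/\Z$ and $t$ in an open interval. By the maximum principle, a solution without zeros at some time has none later. Angenent's theorem \cite{Ang88} states:
\begin{enumerate}[label=(S\arabic*)]
\item If $u\not\equiv0$, then the number of zeros of $u(t)$ is finite for every $t$ and nonincreasing. It drops strictly across each time at which there is a multiple zero.
\end{enumerate}
In particular solutions are unique backwards in time. A function has \emph{at most two sign changes} if it does not take alternating strict signs at four cyclically ordered points. This condition is closed, and a continuous function satisfying it is a uniform limit of smooth functions with at most two zeros, all simple. Call a solution \emph{binodal} if at every time it has a zero and at most two sign changes. From (S1) we obtain:
\begin{enumerate}[label=(S\arabic*),start=2]
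\item Having at most two sign changes is preserved forwards in time, also for continuous initial data.
\item A nonzero binodal solution has exactly two zeros, both simple, at every time.
\end{enumerate}
For (S3), note that the number of zeros equals two outside a discrete set of times, so it never drops.

\begin{Lemma}\label{lem:compact}
Let $u_n$ be binodal solutions of equations \eqref{eq:linear}, on an interval containing $0$, whose coefficients converge in $C^\infty_{\rm loc}$ to those of another such equation. If $\|u_n(0)\|\le1$, then a subsequence converges in $C^\infty_{\rm loc}$ to a binodal solution.
\end{Lemma}

\begin{proof}
Let $\Pi u\in\R^3$ consist of the integrals of $u$ against $1$, $\cos2\pi\theta$ and $\sin2\pi\theta$. We claim that if $u$ has at most two sign changes, then
\begin{equation}\label{eq:moment}
\Big|\int u\phi\Big|\le C\,|\Pi u|\,\|\phi\|_{C^2}\qquad\text{for all }\phi\in C^2.
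\end{equation}
This is clear if $u$ does not change sign. Otherwise $uw\ge0$ for some $w=\pm\sin\pi(\theta-\theta_1)\sin\pi(\theta-\theta_2)$ with $0<|\theta_1-\theta_2|\le\frac12$. Let $l$ be the combination of $1$ and $\sin\pi(2\theta-\theta_1-\theta_2)$ that agrees with $\phi$ at $\theta_1$ and $\theta_2$. Its coefficients are $O(\|\phi\|_{C^1})$, and the interpolation remainder gives $|\phi-l|\le C\|\phi\|_{C^2}|w|$. Hence $|\int u\phi|\le|\int ul|+C\|\phi\|_{C^2}\int uw$. Since $l$ and $w$ are trigonometric polynomials of degree one, \eqref{eq:moment} follows.

Integration by parts and \eqref{eq:moment} give $|\frac d{dt}\Pi u_n|\le C|\Pi u_n|$ on compact time intervals. By Gronwall's inequality in both time directions, $u_n(t)$ is locally uniformly bounded in the dual of $C^2$. Interior parabolic estimates then bound $u_n$ in $C^\infty_{\rm loc}$. Binodality passes to limits.
\end{proof}

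\begin{Lemma}\label{lem:linear}
Suppose that \eqref{eq:linear} is defined for all $t\in\R$, that its coefficients are bounded with all their derivatives, and that $\inf c_2>0$. Then its binodal solutions on $\R$ form a vector space.
\end{Lemma}

\begin{proof}
Let $u,v$ be binodal, put $w_\sigma=u+\sigma v$, and suppose that $w_1$ is not binodal. There are two possibilities.

The first is that $w_1(t)$ has more than two sign changes for some $t=t_0$, and hence for all $t\le t_0$. For such $t$, let $\sigma(t)\in[0,1)$ be the largest number such that $w_\sigma(t)$ has at most two sign changes for all $\sigma\in[0,\sigma(t)]$. By (S2), $\sigma(t)$ is nondecreasing, so it has a limit $\sigma_*<1$ as $t\to-\infty$.

The second is that $w_1(t)$ has no zero for some $t=t_0$, and hence for all $t\ge t_0$. For such $t$, let $\sigma(t)<1$ be the largest $\sigma\in[0,1]$ for which $w_\sigma(t)$ has a zero. It is nonincreasing, so it has a limit $\sigma_*<1$ as $t\to+\infty$.

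In both cases $w_{\sigma(t)}(t)$ has a multiple zero, by maximality. Take $t_n\to-\infty$ in the first case and $t_n\to+\infty$ in the second. Translate time by $t_n$ and divide $u$ and $v$ by $\|u(t_n)\|+\|v(t_n)\|$. By Lemma \ref{lem:compact}, a subsequence converges to binodal solutions $\bar u,\bar v$ of a limit equation, not both zero. The solution $\bar u+\sigma_*\bar v$ has a multiple zero at every time, so it vanishes by (S1). Hence $\bar u+\bar v=(1-\sigma_*)\bar v\neq0$ has exactly two zeros, both simple. The same then holds for $w_1(t_n)$ when $n$ is large, which is a contradiction in either case.
\end{proof}

\section{The semiflow $\Psi$}\label{sec:flow}

The \emph{normal speed} of a smooth path $f_\sigma$ in $\XX^\infty$ is the function
\[u=\beta(\partial_\sigma\hat f_\sigma)=\beta(\partial_y)\,\partial_\sigma f_\sigma.\]
It does not depend on how the curves are parametrized. We study the $\Gamma$-invariant equation
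\begin{equation}\label{eq:flow}
\beta(\partial_t\hat f)=-\kappa.
\end{equation}
Time derivatives of functions on $\hat f$ are taken in the parametrization with $\psi(\partial_t\hat f)=0$. On functions coming from $N$, the operator $\partial_s$ acts as $W+\kappa F$.

\begin{Lemma}\label{lem:variation}
Along a solution of \eqref{eq:flow},
\begin{equation}\label{eq:speed}
\partial_t\hat f=-\kappa H+k^{-1}(\kappa_s+e_2\kappa-q\kappa^2)F,\qquad \partial_t(ds)=(m\kappa^2-e_1\kappa)\,ds.
\end{equation}
For a smooth family of solutions depending on $\sigma$, the function $u=\beta(\partial_\sigma\hat f)$ satisfies
\begin{equation}\label{eq:jacobi}
u_t=k^{-1}u_{ss}+Bu_s+Qu,
\end{equation}
where $B$ and $Q+(m+F(q/k))\kappa^2$ are affine in $\kappa$, with coefficients in $C^\infty(N)$. The curvature $\kappa$ itself satisfies \eqref{eq:jacobi}.
\end{Lemma}

\begin{proof}
Take any path, parametrized so that $\partial_\sigma\hat f=uH+wF$. Evaluating \eqref{eq:structure} on the pair $(\partial_\sigma\hat f,\partial_s\hat f)$ gives
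\begin{equation}\label{eq:var}
\begin{split}
\partial_\sigma(ds)&=(e_1-m\kappa)u\,ds,\qquad w=-k^{-1}\big(u_s+(e_2-q\kappa)u\big),\\
\partial_\sigma\kappa&=w_s+e_4w+\big(m\kappa^2-(e_1+e_3)\kappa+e_5\big)u.
\end{split}
\end{equation}
The case $u=-\kappa$ is \eqref{eq:speed}. For a family of solutions we may assume that $\psi(\partial_\sigma\hat f)=0$ at the time under consideration. Evaluating $d\beta$ on $(\partial_t\hat f,\partial_\sigma\hat f)$ then gives
\[u_t+\partial_\sigma\kappa=(q/k)(\kappa_su-\kappa u_s).\]
On substituting \eqref{eq:var}, the terms in $\kappa_s$ cancel. We get \eqref{eq:jacobi} with
\begin{align*}
B&=\partial_s(k^{-1})+k^{-1}(e_2+e_4-2q\kappa),\\
Q&=-m\kappa^2-\kappa\,\partial_s(q/k)+\partial_s(e_2/k)+k^{-1}e_4(e_2-q\kappa)+(e_1+e_3)\kappa-e_5.
\end{align*}
The last assertion follows by using time translates of one solution.
\end{proof}

In smooth coordinates $\kappa$ is affine in $\ff''$, so \eqref{eq:flow} reads
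\begin{equation}\label{eq:graph}
\ff_t=\mathsf a(\vartheta,\ff,\ff')\,\ff''+\mathsf b(\vartheta,\ff,\ff'),
\end{equation}
with $\mathsf a,\mathsf b\in C^\infty(\NN)$, and $\mathsf a>0$ by \eqref{eq:var}. Solutions therefore exist for a short time, are unique, and depend smoothly on smooth data. On a compact time interval the difference of two solutions satisfies an equation \eqref{eq:linear}. To see this, extend $\mathsf a>0$ and $\mathsf b$ from a compact set containing both lifts to all $1$-jets, and apply the mean value formula.

\begin{Lemma}\label{lem:estimates}
Every solution of \eqref{eq:flow} starting in $\XX^\infty$ exists for all $t\ge0$. For $j\geq0$ and $t_0>0$ there is a constant, independent of the solution, such that
\begin{equation}\label{eq:estimates}
|\partial_s^j\kappa|\le C_j(t_0)\qquad\text{for }t\ge t_0.
\end{equation}
\end{Lemma}

\begin{proof}
By Lemmas \ref{lem:frame} and \ref{lem:variation}, $Q\le C-c\kappa^2$. The maximum principle for $\kappa^2$ gives $\kappa^2\le C(1+1/t)$.

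Put $\kappa_j=\partial_s^j\kappa$ and $\Box=\partial_t-k^{-1}\partial_s^2$. Since $[\partial_t,\partial_s]=(e_1\kappa-m\kappa^2)\partial_s$, induction shows that $\Box\kappa_j=B_j\kappa_{j+1}+R_j$ for $j\geq1$. Here $B_j$ is affine in $\kappa$, and $R_j$ is a polynomial in $\kappa_0,\dots,\kappa_j$ of degree at most two in $\kappa_j$, all with coefficients in $C^\infty(N)$. Suppose that $\kappa_0,\dots,\kappa_{j-1}$ are bounded for $t\ge t_0/2$. Then
\[\Box\kappa_j^2\le-k^{-1}\kappa_{j+1}^2+C(1+|\kappa_j|^3),\qquad \Box\kappa_{j-1}^2\le-k^{-1}\kappa_j^2+C.\]
Let $Z=\kappa_j^2(C'+\kappa_{j-1}^2)$ with $C'=1+32\,C_{j-1}(t_0/2)^2$. The cross term in $\Box Z$ is at most
\[8k^{-1}|\kappa_{j-1}\kappa_{j+1}|\kappa_j^2\le k^{-1}\big(\tfrac12\kappa_j^4+32\kappa_{j-1}^2\kappa_{j+1}^2\big),\]
so $\Box Z\le C-cZ^2$. This bounds $Z$ for $t\ge t_0$ and proves \eqref{eq:estimates}.

By \eqref{eq:speed} and \eqref{eq:estimates}, the lifts converge smoothly in $\NN$ as $t$ approaches any finite time, to a curve on which $\beta=0$ and $\psi>0$. Hence the solution can be continued.
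\end{proof}

\begin{Remark}\label{rem:compact}
The curves which satisfy \eqref{eq:estimates} and lie in a given compact subset of $\OO$ form a precompact subset of $\XX^\infty$ for the $C^\infty$ topology. Indeed, each has a point with $\nu=0$, so its lift meets a fixed compact subset of $\NN$. Its length is bounded above by \eqref{eq:bounds}. It is bounded below because the lift is a noncontractible loop of bounded speed.
\end{Remark}

Write $\Psi_tf$ for the solution starting at $f\in\XX^\infty$. The curves $f_{x,r}$ are in general neither smooth nor spacelike, so we need the following extension. It rests on the exponent $\delta-1$ in \eqref{eq:bounds} being integrable.

\begin{Proposition}\label{prop:semiflow}
The maps $\Psi_t$ extend to a continuous $\Gamma$-equivariant semiflow on $\XX$ with these properties.
\begin{enumerate}[label=(\roman*)]
\item For $t>0$, $\Psi_tf$ is a smooth solution of \eqref{eq:flow} satisfying \eqref{eq:estimates}. The map $\Psi_t:\XX\to\XX^\infty$ is injective, and continuous into the $C^\infty$ topology.
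\item If $f_1<f_2$, then $\Psi_tf_1<\Psi_tf_2$.
\item If $f_1-f_2$ has at most two sign changes, then so does $\Psi_tf_1-\Psi_tf_2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Define the size of a smooth path in $\XX^\infty$ to be $\int\max|u|\,d\sigma$, and let $d(f_1,f_2)$ be the infimum of the sizes of paths from $f_1$ to $f_2$. Since $Q\le C$, the maximum principle for \eqref{eq:jacobi} gives
\[d(\Psi_tf_1,\Psi_tf_2)\le e^{Ct}d(f_1,f_2).\]

Let $f_1,f_2\in\XX^\infty$ lie in a compact set $K$, with $\varepsilon=\|f_1-f_2\|\le1$. Fix $f_*\in\XX^\infty$. Join $f_i$ to $(1-\varepsilon)f_i+\varepsilon f_*$ through $(1-\sigma)f_i+\sigma f_*$, and join the two new curves linearly. On the first two paths $1-|\nu|\ge c\sigma$, and on the third $1-|\nu|\ge c\varepsilon$. By \eqref{eq:bounds}, the total size is at most $C\int_0^\varepsilon\sigma^{\delta-1}d\sigma+C\varepsilon^{\delta-1}\varepsilon$. These are $C^1$ families of spacelike curves, and smoothing them with fixed ends changes the size arbitrarily little. Thus $d(f_1,f_2)\le C_K\varepsilon^\delta$.

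For $t\le T$, comparison with solutions starting above and below $K$ keeps $\Psi_tf_i$ in a compact set. Near that set, the lower bound in \eqref{eq:bounds} shows that a path of small size moves a curve by at most a constant times its size. So for small $\varepsilon$,
\[\|\Psi_tf_1-\Psi_tf_2\|\le C_{K,T}\|f_1-f_2\|^\delta,\qquad 0\le t\le T.\]
Hence $\Psi$ extends by density. Remark \ref{rem:compact} gives the smoothness and continuity in (i). Injectivity follows from backward uniqueness and continuity at $t=0$. For (ii), insert two strictly ordered smooth curves between $f_1$ and $f_2$ and use the maximum principle.

For (iii), assume $f_1\ne f_2$. By (S1) and (S2), there are arbitrarily small $\varepsilon$ for which $P_\varepsilon f_1-P_\varepsilon f_2$ has at most two zeros, all simple. So $f_1$ and $f_2$ have regularizations meeting transversally in at most two points. By (S1) their evolutions meet in at most two points, and we pass to the limit.
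\end{proof}

\section{The surface $\mc S$}\label{sec:S}

\subsection{Solutions of bounded length}
Call $f\in\XX$ \emph{high} if $f>f_{x,0}$ for some $x\in\HH$, and \emph{low} if $f<f_{x,0}$ for some $x$. These conditions are open and $\Gamma$-invariant. They exclude each other, because any two curves $f_{x,0}$ meet.

\begin{Lemma}\label{lem:long}
There is $L_0$ such that every $f\in\XX^\infty$ with $L(f)>L_0$ is high or low.
\end{Lemma}

\begin{proof}
Write $f=\{(\xi,\phi(\xi))\}$, where $\phi$ lifts a circle homeomorphism. The map $\bar\phi=\phi^{-1}+1$ describes the same geodesics with the opposite orientation. Put $\xi_0=0$ and $\xi_{j+1}=\min(\phi(\xi_j),\bar\phi(\xi_j))$.

Suppose first that $\xi_7\ge1$. If $\xi_j<\xi<\xi'<\xi_{j+1}$, then $\xi<\xi'<\phi(\xi)<\phi(\xi')<\xi+1$, so the two corresponding geodesics cross. For three such geodesics taken in order, the crossing angles satisfy $\angle_{12}+\angle_{23}\le\angle_{13}<\pi$, since the triangle they bound has angles $\angle_{12}$, $\angle_{23}$ and $\pi-\angle_{13}$. So each compact subarc of $f$ over $(\xi_j,\xi_{j+1})$ splits into at most two pieces whose extreme geodesics cross at an angle at most $\pi/2$. Seen from the crossing point, each geodesic of such a piece subtends an angle at least $\pi/2$, so it passes within distance $1$ of that point. An element of $\Gamma$ therefore moves the piece into a fixed compact set $K\subset\OO$. Hence $L(f)\le14\,C_K=:L_0$.

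Suppose now that $\xi_7<1$. Four of the seven steps use the same map, say $\phi$, so $\phi^4(0)<1$. The same holds for $\phi_\varepsilon=\phi+\varepsilon$ with $\varepsilon>0$ small, so $\phi_\varepsilon$ has translation number at most $1/4$. If three of the arcs $(\xi,\phi_\varepsilon(\xi))$ covered the circle, then passing from each arc to one containing its right endpoint would give $\phi_\varepsilon^3(\xi)>\xi+1$ for some $\xi$, which is impossible. So the convex hulls of the complementary arcs in the closed Klein disc meet three by three. By Helly's theorem they have a common point $x$. It is not on the boundary, which is covered by the open arcs, and it lies on no geodesic of $f$. Thus $f$ is disjoint from $f_{x,0}$.
\end{proof}

In case (R), define the \emph{action} of $f\in\XX^\infty$ by
\[\mc A(f)=\int_{\hat f}\alpha=\int_{\hat f}\kappa\,ds.\]
It is $\Gamma$-invariant. It also equals the integral over $f$ of the pull-back of $\alpha$ by any smooth section of $p$. As $d\alpha$ descends to an invariant area form on $\OO$, Stokes' theorem shows that $\mc A$ extends continuously to $\XX$, and that $e_5(\mc A(f_2)-\mc A(f_1))$ is the area between the curves when $f_1\le f_2$. By \eqref{eq:structure}, $\frac d{dt}\mc A=-e_5\mc A$ along solutions. Hence $\Psi_t$ preserves the condition $\mc A=0$.

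\begin{Proposition}\label{prop:balanced}
There are a continuous $\Gamma$-invariant function $r$ on $\HH$ and a constant $L_1$ such that, for every $t>0$, the curves $f_x^t=\Psi_tf_{x,r(x)}$ meet pairwise and have length at most $L_1$. In case {\rm(R)} they have zero action.
\end{Proposition}

\begin{proof}
Our curves will also meet at $t=0$. This gives $|r(x)-r(x')|\le\operatorname{dist}(x,x')$, so continuity is automatic.

\emph{Case} (R). Suppose that $f\in\XX$ is disjoint from $f_{x,0}$ and contains a geodesic $o$ at distance $R$ from $x$. We claim that the area between the two curves is at least $c(R-2)$. Since $f$ is $1$-Lipschitz, every geodesic separating $x$ from $o$, and oriented like $o$, lies between them. This includes those that cross the perpendicular from $x$ to $o$ at distance at least $1$ from $o$, at an angle within $\pi/4$ of a right angle. By cocompactness, each unit segment of the perpendicular contributes an area at least $c>0$. The claim follows.

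Consequently $r\mapsto\mc A(f_{x,r})$ is a homeomorphism of $\R$. Let $r(x)$ be its zero. The curves $f_x^t$ have zero action, so they meet pairwise. Let $f$ be a curve of zero action with $L(f)>L_0$. By Lemma \ref{lem:long} it is disjoint from some $f_{x,0}$, and we may assume that $x$ is in a compact fundamental domain. Then $\mc A(f_{x,0})$ is bounded, so by the claim $f$ lies in a fixed compact set. This bounds $L(f)$.

\emph{Case} (G). Since $e_1=0$, length is nondecreasing along solutions by \eqref{eq:speed}. Call $f\in\XX^\infty$ \emph{long} if $L(f)>L_0$. By Lemma \ref{lem:long} and continuity, a long high curve stays long and high under $\Psi_t$, and likewise for low curves.

Both kinds exist. Take a short smooth spacelike arc $J\subset\OO$ and a proper closed arc $I\subset\partial\HH$ containing $[\xi,\eta]$ for all $(\xi,\eta)\in J$. Choose $\gamma\in\Gamma$ with no fixed point in $I$. Given $n$ and $x$, for large $l$ the arcs $\gamma^{jl}I$, $1\le j\le n$, are short and disjoint. The arcs $\gamma^{jl}J$ then lie below $f_{x,-1}$, and together they form the graph of a $1$-Lipschitz function on a closed set. The minimum of $f_{x,-1}$ and the largest $1$-Lipschitz extension of this function is a low element of $\XX$ containing all $n$ arcs. Its regularizations converge in $C^1$ inside these arcs, so they eventually have length at least $nL(J)/2$. High curves are obtained symmetrically.

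Now let
\[\mc U=\{f\in\XX:\ \Psi_tf>f_*\text{ for some }t\ge0\text{ and some long high curve }f_*\}.\]
This set is open and $\Gamma$-invariant, and its elements are high at all large times. It contains $f_{x,r}$ for large $r$. It does not contain $f_{x,r}$ for very negative $r$, since that curve is below a long low curve and so stays low. Hence there is $r(x)$ with $f_{x,r(x)}\in\partial\mc U$.

If $f_1,f_2\in\partial\mc U$, then $\Psi_tf_1$ and $\Psi_tf_2$ meet for every $t\ge0$. Otherwise, say, $\Psi_tf_1>\Psi_tf_2$. Then $\Psi_tf_1>\Psi_tf_3$ for some $f_3\in\mc U$ near $f_2$, and Proposition \ref{prop:semiflow}(ii) puts $f_1$ in the open set $\mc U$, a contradiction. In particular $r(x)$ is unique, and therefore $\Gamma$-invariant.

Finally, suppose that $f\in\partial\mc U$ and that $\Psi_tf$ is long for some $t>0$. If it is high, pushing it slightly down gives a long high curve below it, so $f\in\mc U$. If it is low, some element of $\mc U$ near $f$ is also long and low at time $t$, and so stays low. Both are impossible, and we may take $L_1=L_0$.
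\end{proof}

\subsection{The limit family}

\begin{Proposition}\label{prop:S}
There is a $\Gamma$-invariant set $\mc S\subset\XX^\infty$ whose lifts partition $\NN$, and any two of whose elements meet transversally in exactly two points. In case {\rm(R)} its elements have zero action. If we index them by $\zeta=(\ff(0),\ff'(0))$, then
\[\mc J(\zeta,\vartheta)=\big(\vartheta,\ff_\zeta(\vartheta),\ff'_\zeta(\vartheta)\big)\]
is a $C^1$ diffeomorphism from $\mc S\times\R/\Z$ onto $\NN$.
\end{Proposition}

\begin{proof}
Let $\mc S_t=\{f_x^t:x\in\HH\}$ for $t>0$. For $x\neq x'$, Propositions \ref{prop:semiflow} and \ref{prop:balanced} show that $\ff^t_x-\ff^t_{x'}$ is a nonzero binodal solution. By (S3) the two curves are nowhere tangent, so their lifts are disjoint. The lifts thus define a continuous injection $\HH\times\R/\Z\to\NN$. Its image is open by invariance of domain, and closed because it is the $\Gamma$-orbit of a compact set. So the lifts of $\mc S_t$ partition $\NN$.

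For $t\ge1$ these lifts have uniformly bounded diameter and, by \eqref{eq:speed} and \eqref{eq:estimates}, move with uniformly bounded speed. Since $\XX$ is a separable metric space, there is a sequence $t_n\to\infty$ such that $\mc S_{t_n}$ converges in the sense of Kuratowski to a closed set $\mc S\subset\XX$. By Remark \ref{rem:compact}, $\mc S\subset\XX^\infty$, and its lifts cover $\NN$. It is $\Gamma$-invariant, and has zero action in case (R).

If $f=\lim f_{x_n}^{t_n}\in\mc S$, then a subsequence of $f_{x_n}^{t_n+t}$ converges to a solution $f(t)$, $t\in\R$, with $f(0)=f$, $L\le L_1$ and $|\partial_s^j\kappa|\le C_j(1)$. By backward uniqueness and compactness, this solution is determined by $f$ and depends continuously on it in $C^\infty_{\rm loc}$. The difference of two such solutions is a limit of binodal ones, so it is binodal. By (S3), distinct elements of $\mc S$ meet transversally in exactly two points. Hence the lifts partition $\NN$, and by compactness the curve through a point of $\NN$ depends continuously on that point. In particular $\zeta$ identifies $\mc S$ with the open disc $\{\vartheta=0\}\subset\NN$.

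It remains to prove differentiability. Let $\zeta_n\neq\zeta_n'$ both tend to $\zeta$, and put
\[v_n(t)=\frac{\ff_{\zeta_n}(t)-\ff_{\zeta'_n}(t)}{\|\ff_{\zeta_n}-\ff_{\zeta'_n}\|},\]
where the norm is taken at time $0$. By Lemma \ref{lem:compact} and a diagonal argument, a subsequence converges in $C^\infty_{\rm loc}$ to a nonzero element $v$ of the set $E$ of binodal solutions on $\R$ of the linearization of \eqref{eq:graph} along $\ff_\zeta(t)$.

Multiplication by $\beta(\partial_\yy)\neq0$ turns this linearization into \eqref{eq:jacobi}. Use $s/L(f_\zeta(t))$ as the coordinate on the circle, measured from a point moving with $\psi(\partial_t\hat f)=0$. The length is bounded above and below, so by \eqref{eq:speed} and \eqref{eq:estimates} the resulting equation satisfies the hypotheses of Lemma \ref{lem:linear}. Therefore $E$ is a vector space.

Let $\mathrm{ev}:E\to\R^2$ send $v$ to the value of $(v,v_\vartheta)$ at $\vartheta=t=0$. It is injective by (S3). Along the subsequence,
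\[(\zeta_n-\zeta_n')/\|\ff_{\zeta_n}-\ff_{\zeta_n'}\|\longrightarrow \mathrm{ev}(v)\neq0.\]
The direction of $\zeta_n-\zeta_n'$ is arbitrary, so $\mathrm{ev}$ is an isomorphism. As the argument applies to every subsequence, at time $0$ we get
\[\ff_{\zeta_n}-\ff_{\zeta_n'}=\mathrm{ev}^{-1}(\zeta_n-\zeta_n')+o(|\zeta_n-\zeta'_n|)\qquad\text{in every }C^j(\R/\Z).\]
So $\zeta\mapsto\ff_\zeta\in C^j(\R/\Z)$ is strictly differentiable at every point, and hence $C^1$. Its derivative in any nonzero direction has only simple zeros, which says that $d\mc J$ is invertible. Since $\mc J$ is bijective, the proof is complete.
\end{proof}

\section{The conjugacy $\Phi$ and proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{Lemma}\label{lem:fibration}
There is a smooth circle bundle $\varpi:N\to M$, homotopic to $\pi$, whose fibres in $\NN$ are the lifts of curves $f_x\in\XX^\infty$, $x\in\widetilde M$. Any two of these curves meet transversally in exactly two points. In case {\rm(R)} they have zero action.
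\end{Lemma}

\begin{proof}
The group $\Gamma$ permutes the compact fibres of the $C^1$ submersion $\NN\to\mc S$. So it acts on the disc $\mc S$ by $C^1$ diffeomorphisms, properly and cocompactly, and freely since it has no torsion. Give $\mc S/\Gamma$ a compatible smooth structure and lift it to $\mc S$.

For $x\in\mc S$ and $o=(\vartheta,\yy)\in\OO$, put $G^0(x,o)=\yy-\ff_x(\vartheta)$. Take a smooth compactly supported $\chi\ge0$ on $\mc S$ which is positive on a fundamental domain, and set
\[G(x,o)=\sum_{\gamma\in\Gamma}\chi(\gamma x)\,G^0(\gamma x,\gamma o).\]
Each function $G^0(\gamma x,\gamma\,\cdot\,)$ is positive above the curve $x$ and negative below it, with nonzero differential along it. So the same is true of $G(x,\cdot)$. Both $G$ and its differential $d_oG$ along $\OO$ are $C^1$. Mollifying $\ff_x(\vartheta)$ in $(x,\vartheta)$ in this formula gives smooth invariant functions $G_n$ with $G_n\to G$ and $d_oG_n\to d_oG$ in $C^1_{\rm loc}$.

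Work in a small invariant neighbourhood of $\{G=0\}$, a set which is compact modulo $\Gamma$. For $n$ large and $|e|$ small, the implicit function theorem shows that $\{G_n(x,\cdot)=e\}$ is a curve in $\XX^\infty$. Its graph function and the $\vartheta$-derivative of that function converge, in $C^1_{\rm loc}$ with respect to $(x,\vartheta,e)$, to those of $\{G(x,\cdot)=e\}$.

In case (G) take $e_n=0$. In case (R) the actions $\mc A_n(x,e)$ of these curves are $\Gamma$-invariant. They converge in $C^1$ to a function which vanishes at $e=0$ and has nonzero $e$-derivative there. So $\mc A_n(x,e_n(x))=0$ defines smooth invariant functions $e_n$ tending to $0$ in $C^1$.

Let $f_x=\{G_n(x,\cdot)=e_n(x)\}$. The lifts of this smooth equivariant family define maps $\mc J_n:\mc S\times\R/\Z\to\NN$, which converge to $\mc J$ in $C^1_{\rm loc}$. By equivariance and cocompactness, for large $n$ the map $\mc J_n$ is a local diffeomorphism everywhere, and a covering. It is surjective on $\pi_1(\NN)=\Z$, so it is a diffeomorphism. We obtain a smooth circle bundle $\varpi:N\to\mc S/\Gamma$.

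Distinct curves $f_x$ are transverse, since their lifts are disjoint. Their number of intersections is therefore constant on the connected set of pairs $x\ne x'$. It equals two for large $n$, as one sees on a fixed pair. Finally, $\varpi$ and $\pi$ both induce the quotient of $\pi_1(N)$ by its centre. By the Dehn--Nielsen--Baer theorem we can identify $\mc S/\Gamma$ with $M$ so that they are homotopic.
\end{proof}

\subsection{Proof of Item a}
The fibres of $\varpi$ are tangent to a smooth vector field $Y=W+\kappa F$. Both $F$ and $Y$ lie in $\ker\beta$, and $\beta([F,Y])=-k$. Hence $F$, $Y$ and $[F,Y]$ form a frame. Define
\[\Phi:N\to SM,\qquad \Phi(z)=\frac{d\varpi(F_z)}{|d\varpi(F_z)|}.\]
The derivative of $d\varpi(F)$ along a fibre is $d\varpi([Y,F])$, which is independent of $d\varpi(F)$. So $\Phi$ is a covering on each fibre, and its degree is the ratio of the Euler numbers of the two bundles. Both have absolute value $|\chi(M)|$, the order of the torsion of $H_1(N;\Z)$. Thus $\Phi$ is a diffeomorphism, and it preserves the marking. At $(x,v)\in SM$ the vector $\Phi_*F$ projects to a positive multiple of $v$, which means that $\Phi_*F=\varrho\,(X+\lambda V)$. \qed

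\subsection{Proof of Item b}\label{ssec:finsler}
We use case (R); the preceding argument applies to it as well. Since $\alpha$ has zero integral on each fibre, there is a unique $\tau\in C^\infty(N)$, with zero $\psi$-mean on each fibre, such that $\alpha'=\alpha+d\tau$ vanishes on $Y$. So $\alpha'_z=\Lambda(z)\circ d\varpi$ for a bundle map $\Lambda:N\to T^*M$, which pulls the Liouville form back to $\alpha'$.

The first derivative of $\Lambda$ along a fibre corresponds to $\mc L_Y\alpha'=-e_5\beta$, and the second to $-e_5\mc L_Y\beta$. They are independent, because $\beta(F)=0$ and $(\mc L_Y\beta)(F)=-k$. The first derivative annihilates $d\varpi(F)$, so it turns exactly once, by the proof of Item a. Therefore $\Lambda$ embeds the fibre over $x$ as a convex curve $\Sigma_x\subset T_x^*M$ with nowhere vanishing curvature.

These curves need not surround the origin. We claim that there is $\mu\in C^\infty(M)$ with $d\mu(x)$ strictly inside $\Sigma_x$ for every $x$.

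Let $x_0\ne x$ in $\widetilde M$. The orbits in $\NN$ meeting both fibres are the two points of $f_{x_0}\cap f_x$. At one of them $f_{x_0}$ has the larger slope, and at the other the smaller. By Lemma \ref{lem:lift}, exactly one orbit segment runs forwards from the fibre over $x_0$ to the fibre over $x$. By transversality it depends smoothly on $(x_0,x)$. Let $z(x_0,x)$ be its endpoint and let $D(x_0,x)$ be the integral of $\alpha'$ along it. Since $\iota_Fd\alpha'=0$ and $\alpha'$ vanishes on the fibres,
\[d_xD(x_0,x)=\Lambda(z(x_0,x))\in\Sigma_x.\]
In particular $D$ is uniformly Lipschitz in $x$. Also $D$ differs by at most $2\max|\tau|$ from the duration of the segment, so $D\ge c\operatorname{dist}(x_0,x)-C$. For a large constant $R$, and with the hyperbolic area element, the function
\[\mu_0(x)=-\frac1R\log\int_{\widetilde M}e^{-RD(x_0,x)}\,dx_0\]
is therefore finite and descends to $M$. It is $C^1$ by dominated convergence, and $d\mu_0(x)$ is the barycentre of a probability measure on $\Sigma_x$. This measure has no atoms, since the projection of one orbit has zero area. By strict convexity, $d\mu_0(x)$ is strictly inside $\Sigma_x$. A smooth $C^1$-approximation $\mu$ of $\mu_0$ proves the claim.

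Now $\Lambda_1=\Lambda-d\mu$ is a diffeomorphism onto the unit cotangent bundle of a Finsler metric. It pulls the Liouville form back to $\alpha+d\tau_1$, where $\tau_1=\tau-\mu\circ\varpi$. This is a contact form, so $1+F\tau_1$ vanishes nowhere. It equals $1$ at a critical point of $\tau_1$, so it is positive. Hence $\Theta(z)=\varphi_{\tau_1(z)}(z)$ is a diffeomorphism isotopic to the identity, and $\Theta^*\alpha=\alpha+d\tau_1$. The required map is $\Lambda_1\circ\Theta^{-1}$. \qed

\section{The marked length spectrum and the entropy of $F$}\label{sec:mls}

\subsection{Proof of Items c and d}
The condition in Item c is clearly necessary. Conversely, assume that it holds. Conjugating the flip $v\mapsto-v$ by $h$ gives an orbit equivalence between $\varphi_t$ and $\varphi_{-t}$ which preserves periods. By the Liv\v{s}ic theorem \cite[Chapter 19]{KH95}, it can be adjusted along orbits to a conjugacy $\iota$, with $\iota\circ\varphi_t=\varphi_{-t}\circ\iota$. A continuous conjugacy between smooth contact Anosov flows in dimension three is smooth, by \cite{FO87} and \cite{LM88}; see also \cite{GRH22}. As $\ker\alpha$ is the sum of the strong stable and unstable bundles, $\iota^*\alpha=-\alpha$.

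The lift of $\iota$ to $\NN$ commutes with $\Gamma$ and acts on $\OO$ by reversing geodesics. So it preserves spacelike half-lines and reverses the order of $\XX$. The map $\iota^2$ preserves each orbit and commutes with the flow, so by transitivity it equals $\varphi_c$ for a constant $c$. It commutes with $\iota$, which forces $c=0$.

We now repeat the construction symmetrically. In Lemma \ref{lem:frame} take $\omega^s=\iota^*\omega^u$ after the averaging, and replace the smooth form $\psi$ by $\frac12(\psi+\iota^*\psi)$. Then $\iota^*\psi=\psi$ and $\iota^*\beta=-\beta$. Both sides of \eqref{eq:flow} change sign under $\iota$, so $\iota$ commutes with $\Psi_t$. Each $f_{x,0}$ is $\iota$-invariant and $\mc A\circ\iota=-\mc A$. Thus $r\equiv0$, and every curve in $\mc S$ is $\iota$-invariant.

In Lemma \ref{lem:fibration}, replace $G(x,o)$ by $G(x,o)-G(x,\iota o)$, and likewise for $G_n$. Then $e_n=0$ and $\varpi\circ\iota=\varpi$. In \S\ref{ssec:finsler}, uniqueness gives $\tau\circ\iota=-\tau$, so $\Lambda\circ\iota=-\Lambda$. Each $\Sigma_x$ is thus symmetric about the origin. We may take $\mu=0$, and the metric is reversible. This proves Item c.

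By \cite[Theorem 1.2]{AASS23}, every Finsler metric on $M$ satisfies $h_{\rm top}^2\cdot\mathrm{area}\ge|\chi(M)|$, and $h_{\rm top}^2\cdot\mathrm{area}\ge4|\chi(M)|$ if it is reversible. Here the area is that of Holmes and Thompson, which for the metric of Item b equals $\frac1{2\pi}\int|\alpha\wedge d\alpha|$. Item d follows. \qed

\subsection{Thermostats with a dominated splitting}\label{ssec:dominated}
A flow on a closed $3$-manifold is \emph{projectively Anosov} if its normal bundle has a dominated splitting. This holds whenever its generator is nowhere zero and tangent to two transverse contact structures inducing opposite orientations \cite{Mit95,ET98}. Moving one of the two structures by a bundle isomorphism, as is done for the weak foliations in \cite{CP25}, gives the example announced in the Introduction.

\begin{Proposition}
Give $M$ a hyperbolic metric. For every $u\in C^\infty(M)$, the thermostat with $\lambda(x,v)=-du_x(v)-\frac12\sin u(x)$ is projectively Anosov. For suitable $u$ it has an attracting closed orbit, and so it is not Anosov.
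\end{Proposition}

\begin{proof}
Let $\{\alpha_0,\beta_0,\psi_0\}$ be the coframe dual to $\{X,[V,X],V\}$, so that $d\beta_0=\alpha_0\wedge\psi_0$ and $d\psi_0=\alpha_0\wedge\beta_0$. Put $\omega=\psi_0-\frac12\beta_0$ and $\Omega=\alpha_0\wedge\beta_0\wedge\psi_0$. Then $\beta_0\wedge d\beta_0=-\Omega$ and $\omega\wedge d\omega=\frac34\Omega$. Let $\mc I$ rotate the fibre over $x$ by the angle $u(x)$. It preserves orientation, and
\[\mc I^*\omega=\psi_0+du+\tfrac12\sin u\;\alpha_0-\tfrac12\cos u\;\beta_0.\]
The contact structures $\ker\beta_0$ and $\ker\mc I^*\omega$ induce opposite orientations. They are transverse, since only the first contains $V$. Both contain $X+\lambda V$, which proves the first assertion.

Now let $y$ be the signed distance to an oriented simple closed geodesic, positive on its left, and take $u=4y$ near it. The geodesic is an orbit of the thermostat. The linearized equation along it is $\ddot y-y=-4\dot y-2y$, whose exponents $-2\pm\sqrt3$ are both negative.
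\end{proof}

\end{document}
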